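\documentclass[12pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large\textbf{Superpolynomial growth of the cyclicity\\ of hyperbolic polycycles}}

\medskip
Claude. Autonomous unpublished manuscript
\end{center}

\tableofcontents
\newpage

\begin{abstract}
We prove that the number of limit cycles born from a generic hyperbolic polycycle is not bounded by any polynomial in the number $n$ of its saddles. For every large $n$ there is an open set of characteristic numbers, all lying between $1/3$ and $3$, for which every generic $n$-parameter unfolding produces at least $n^{\frac1{12}\sqrt{\ln n/\ln\ln n}}$ hyperbolic limit cycles. Consequently, the maximal cyclicity $E(k)$ of elementary polycycles in generic $k$-parameter families grows faster than every power of $k$.
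\end{abstract}

\section{Introduction}\label{sec:intro}

All vector fields and families in this paper are $C^\infty$-smooth and are defined on an oriented surface, for instance the plane or the sphere.

\begin{definition}
A \textit{hyperbolic polycycle with $n$ saddles} of a field $v_0$ is a closed curve $\gamma$ made of distinct hyperbolic saddles $S_1,\ldots,S_n$ and $n$ separatrix connections, the $i$-th of which goes from $S_i$ to $S_{i+1}$ (indices are taken modulo $n$).
\end{definition}

If the eigenvalues at $S_i$ are $\mu_i^-<0<\mu_i^+$, then $\lambda_i=|\mu_i^-|/\mu_i^+$ is the \textit{characteristic number} of $S_i$. The two connections that meet at $S_i$ bound a hyperbolic sector. We put $\sigma_i=1$ if this sector lies to the left of $\gamma$ and $\sigma_i=-1$ otherwise, and we call $\sigma=(\sigma_1,\ldots,\sigma_n)$ the \textit{type} of $\gamma$. Monodromic polycycles are those with all $\sigma_i$ equal.

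Let $V=\{v_\delta\}$, $\delta\in(\R^k,0)$, be a family containing $v_0$. We call $V$ a \textit{generic unfolding} of $\gamma$ if the map that sends $\delta$ to the splittings of the $n$ connections has rank $n$ at $\delta=0$. We say that \textit{$R$ limit cycles are born from $\gamma$} if, along some sequence $\delta\to0$, the field $v_\delta$ has $R$ distinct limit cycles, all of which tend to $\gamma$ in the Hausdorff metric. The supremum of such $R$ is the \textit{cyclicity} of $\gamma$ in $V$.

Hyperbolic polycycles are the simplest \textit{elementary} polycycles, that is, polycycles each of whose singular points has a nonzero eigenvalue. Let $E(k)$ be the maximal cyclicity of a nontrivial elementary polycycle in a generic $k$-parameter family on the sphere. Estimating $E(k)$ is the quantitative part of the Hilbert--Arnold problem for elementary polycycles. It is known that $E(k)=k$ for $k\le3$, see \cite{Trif} and the survey in \cite{D1}. Ilyashenko and Yakovenko \cite{IY} showed in 1995 that $E(k)$ is finite, and in 2003 Kaloshin \cite{K} proved that
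\begin{align*}
E(k)\le 2^{25k^2}.
\end{align*}
For polycycles with a fixed number of vertices, Kaleda and Shchurov \cite{KS} obtained a bound polynomial in $k$. Finiteness of the number of limit cycles in generic families with arbitrary singular points has recently been announced in \cite{HA}.

The lower bounds are of a very different size. Mourtada proved that hyperbolic polycycles with generic characteristic numbers have finite cyclicity \cite{M2}, and he found such a polycycle with four saddles and five limit cycles (see the accounts in \cite{BGS,P}). For arbitrary $n$, Buzzi, Gasull and Santana \cite{BGS} gave conditions for the birth of up to $n$ cycles. Dukov \cite{D2} obtained $n+1$ cycles in $(n+1)$-parameter families when $\lambda_1\cdots\lambda_n=1$. In their recent work on Hilbert numbers, Liu, Qin and Sun \cite{LQS} constructed compositions of $n$ power maps and affine maps, the standard models of Poincar\'e maps of polycycles, with about $n^{1.11}$ fixed points.

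Dukov \cite{D1} also proved that, for generic characteristic numbers, the \textit{multiplicity} of a limit cycle born from $\gamma$ is at most $n$. This makes it natural to ask: \textit{is the number of limit cycles born from a generic hyperbolic polycycle bounded by a polynomial in $n$?} We show that it is not.

\paragraph{Main results.}
Put
\begin{align*}
\Phi(n)=n^{\frac1{12}\sqrt{\ln n/\ln\ln n}}.
\end{align*}

\begin{theorem}\label{th:main}
For every sufficiently large $n$ and every $\sigma\in\{\pm1\}^n$ there is a nonempty open set $U\subset(1/3,3)^n$ with the following property. Let $\gamma$ be a hyperbolic polycycle of type $\sigma$ with $(\lambda_1,\ldots,\lambda_n)\in U$. Then in every generic unfolding at least $\Phi(n)$ hyperbolic limit cycles are born from $\gamma$.
\end{theorem}

The genericity condition in \cite{D1} removes only an algebraic hypersurface from $U$. Thus there are generic polycycles for which all multiplicities are at most $n$ while the cyclicity is at least $\Phi(n)$.

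\begin{corollary}
$E(k)\ge\Phi(k)$ for all large $k$. In particular, $E(k)/k^A\to\infty$ for every $A$.
\end{corollary}

\begin{proof}
Take a convex $k$-gon $\{l_1\ge0,\ldots,l_k\ge0\}$, where the $l_i$ are affine functions and the sides are numbered counterclockwise. Let $e_i$ be the counterclockwise direction vector of the $i$-th side. For any positive smooth functions $\alpha_i$, the boundary of the polygon is a monodromic hyperbolic polycycle of the field
\begin{align*}
v_0=\sum_i\alpha_i\Big(\prod_{j\ne i}l_j\Big)e_i.
\end{align*}
At the common vertex of the sides $i-1$ and $i$, the characteristic number is a fixed positive multiple of $\alpha_{i-1}/\alpha_i$. Hence the $\alpha_i$ can be chosen so that the characteristic numbers form a point of $U$.

For each $i$ add to $v_0$ the field $\delta_i\chi_i\nabla l_i$, where $\chi_i\ge0$ is a bump function near the midpoint of the $i$-th side. This gives a generic unfolding, which we extend from a neighbourhood of the polygon to the sphere. By the implicit function theorem, every nearby $k$-parameter family is a generic unfolding of a monodromic polycycle with characteristic numbers in $U$. So Theorem \ref{th:main} applies to an open set of $k$-parameter families.
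\end{proof}

Theorem \ref{th:main} rests on a statement about maps of the line.

\begin{definition}
A \textit{word} is a finite composition of increasing affine maps and of the maps $x\mapsto x^2$ and $x\mapsto\sqrt x$, in which the last two occur equally often. Both nonlinear maps are considered for $x>0$ only. The \textit{length} of a word is the number of its nonlinear letters.
\end{definition}

A word is an increasing analytic diffeomorphism defined on an open half-line or on $\R$. Its inverse is a word of the same length.

\begin{theorem}\label{th:words}
For every sufficiently large $n$ there is a word of length at most $(n-1)/2$ with at least $\Phi(n)$ hyperbolic fixed points.
\end{theorem}

The proof has two parts. In Section \ref{sec:reduction} we realize words as limits of rescaled Poincar\'e maps, and we show that words close to the identity can add and multiply functions. The problem is thereby reduced to finding a polynomial that has a short formula and many positive roots. Such a polynomial is constructed in Section \ref{sec:poly}. Apart from standard facts, the only result we use without proof is the asymptotic formula (\ref{eq:dulac}).

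Several ingredients have earlier sources. First variations of words were used to produce fixed points in \cite{LQS}. Evaluation of formulas by commutators goes back to Barrington \cite{Ba} and to Ben-Or and Cleve \cite{BC}. Minimization problems whose solutions read off the digits of a parameter, by means of separated scales and repeated copies of subproblems, appear in the lower bounds for parametric shortest paths of Carstensen \cite{C} and of Mulmuley and Shah \cite{MS}. For their relation to arithmetic formulas see \cite{HY}. Extraction of coefficients by interpolation is a device of Ben-Or, see \cite{NW}. The main new element is the quadratic form (\ref{eq:Q}). It reads $d^2$ digits, although its recursion has depth $d$ and its global coupling has rank at most $d$.

\section{From polycycles to polynomials}\label{sec:reduction}

\subsection{Correspondence maps}

Let $V$ be a generic unfolding of $\gamma$. Choose a short transversal $\Gamma_i$ to the $i$-th connection, with a coordinate that increases to the left of $\gamma$, and put $\Gamma_0=\Gamma_n$. For each $\delta$ place the origin of $\Gamma_i$ on the incoming separatrix of $S_{i+1}$. The coordinate $\tau_i$ of the point where the outgoing separatrix of $S_i$ meets $\Gamma_i$ is the \textit{splitting} of the $i$-th connection. After passing to an $n$-parameter subfamily we may take $\tau=(\tau_1,\ldots,\tau_n)$ as the parameter.

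The map along the phase curves from $\Gamma_{i-1}$ to $\Gamma_i$ is defined for small $x$ with $\sigma_ix>0$. It has the form
\begin{align*}
f_i(x)=\tau_i+\sigma_i\Delta_i(\tau,\sigma_ix),
\end{align*}
where $\Delta_i(\tau,x)$ is positive, and smooth for $x>0$. Let $\lambda_i(\tau)$ be the characteristic number of the perturbed saddle. It depends smoothly on $\tau$, and $\lambda_i(0)=\lambda_i$. By Mourtada's theorem on the Dulac map (\cite{M1}, see also \cite{MV}), there is a constant $C_i>0$ such that
\begin{align}
\Delta_i(\tau,x)=x^{\lambda_i(\tau)}\big(C_i+o(1)\big),\qquad
\Delta_i'(\tau,x)=x^{\lambda_i(\tau)-1}\big(\lambda_iC_i+o(1)\big)\label{eq:dulac}
\end{align}
as $(\tau,x)\to0$. A prime always denotes the derivative in $x$. Small fixed points of the Poincar\'e map $\Delta=f_n\circ\cdots\circ f_1$ correspond to closed orbits that cross each transversal once.

\subsection{The model equation}

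For $\sigma=\pm1$ and $\lambda>0$ put $\pi_{\sigma,\lambda}(x)=\sigma(\sigma x)^\lambda$ on the half-line $\sigma x>0$. A \textit{chain} of type $(\sigma_1,\ldots,\sigma_r)$ with exponents $\lambda_1,\ldots,\lambda_r$ is a composition
\begin{align*}
W=g_r\circ\cdots\circ g_1,\qquad g_i(x)=a_i+\pi_{\sigma_i,\lambda_i}(x),\quad a_i\in\R.
\end{align*}
Our model for the equation of limit cycles is
\begin{align}
W(x)=bx,\qquad b>0.\label{eq:model}
\end{align}

\begin{lemma}\label{lmm:chain}
Suppose that a word $w$ of length $L$ has $R$ hyperbolic fixed points, and that at least $L$ of the signs $\sigma_1,\ldots,\sigma_r$ equal $1$. Then there are $b>0$ and a chain of type $(\sigma_1,\ldots,\sigma_r)$ for which (\ref{eq:model}) has at least $R$ simple roots. The exponents of this chain lie in $\{1/2,1,2\}$ and have product $1$.
\end{lemma}

\begin{proof}
Assign the nonlinear letters of $w$, in their order, to $L$ positions $i$ with $\sigma_i=1$. For each remaining position $i$ insert at the corresponding place of $w$ the map
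\begin{align*}
x\mapsto\pi_{\sigma_i,1}(x+\sigma_ic)-\sigma_ic.
\end{align*}
It is the identity on the half-line $\sigma_ix>-c$, so for large $c$ the insertions do not change $w$ near the $R$ fixed points. We obtain a composition
\begin{align*}
A_r\circ\pi_{\sigma_r,\lambda_r}\circ\cdots\circ A_1\circ\pi_{\sigma_1,\lambda_1}\circ A_0
\end{align*}
with increasing affine maps $A_i$ and with exponents as required. After conjugation by $A_0$ we may assume that $A_0=\id$.

Put $c_0=1$. Since $\pi_{\sigma,\lambda}$ is positively homogeneous, we can successively write $A_i(\pi_{\sigma_i,\lambda_i}(c_{i-1}x))=c_ig_i(x)$ with suitable $c_i>0$ and $a_i$. The composition then equals $c_rW$, and we take $b=1/c_r$.
\end{proof}

\subsection{Passage to the limit as $\tau,x\to0$. Birth of limit cycles}

Rescaling a chain changes the constant $b$, unless the product of the exponents is $1$. We use the last saddle to compensate for this. The cycles will pass it at an almost constant distance, so that it acts as an affine map whose slope we can choose.

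\begin{proposition}\label{prop:birth}
Let $\gamma$ be a hyperbolic polycycle of type $\sigma$ with $n\ge3$ saddles, and let
\begin{align}
\lambda_1\cdots\lambda_{n-1}<1<\lambda_1\cdots\lambda_n.\label{eq:products}
\end{align}
Suppose that (\ref{eq:model}) has $R$ simple roots for some $b>0$ and some chain $W$ of type $(\sigma_1,\ldots,\sigma_{n-1})$ with exponents $\lambda_1,\ldots,\lambda_{n-1}$. Then in every generic unfolding $R$ hyperbolic limit cycles are born from $\gamma$.
\end{proposition}

\begin{proof}
For small $\rho>0$ define $\rho_0,\ldots,\rho_{n-1}$ and $A$ by
\begin{align*}
\rho_0=\rho,\qquad \rho_i=C_i\rho_{i-1}^{\lambda_i},\qquad \lambda_nC_nA^{\lambda_n-1}\rho_{n-1}=\rho/b.
\end{align*}
Put $\Pi=\lambda_1\cdots\lambda_{n-1}$ and $\theta=(1-\Pi)/(\lambda_n-1)$. Then $\rho_{n-1}=\mathrm{const}\cdot\rho^\Pi$ and $A=\mathrm{const}\cdot\rho^\theta$. Condition (\ref{eq:products}) gives $0<\theta<\Pi$. Hence $A\to0$ and $\rho_{n-1}=o(A)$ as $\rho\to0$.

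Set
\begin{align*}
\tau_i=a_i\rho_i\quad(i\le n-2),\qquad \tau_{n-1}=a_{n-1}\rho_{n-1}+\sigma_nA.
\end{align*}
By (\ref{eq:dulac}), if $\rho$ is small and $|\tau_n|\le A^{\lambda_n/2}$, then $0<\Delta_n(\tau,A)<A^{\lambda_n/2}$. The intermediate value theorem therefore gives $\tau_n$ in this range such that
\begin{align}
\tau_n+\sigma_n\Delta_n(\tau,A)=0.\label{eq:taun}
\end{align}

With this choice $|\tau|=O(\rho^c)$ for some $c>0$, and therefore $\rho^{\lambda_i(\tau)-\lambda_i}\to1$ for all $i$. Each of the numbers $\rho_i$ and $A$ is a constant times a positive power of $\rho$. So (\ref{eq:dulac}) yields
\begin{align*}
\frac{f_i(\rho_{i-1}X)}{\rho_i}\to g_i(X)\quad(i\le n-2),\qquad
\frac{f_{n-1}(\rho_{n-2}X)-\sigma_nA}{\rho_{n-1}}\to g_{n-1}(X),
\end{align*}
in the $C^1$ norm on compact subsets of the domains of the limits. The function $X\mapsto f_n(\sigma_nA+\rho_{n-1}X)/\rho$ vanishes at $X=0$ by (\ref{eq:taun}). Its derivative is
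\begin{align*}
\frac{\rho_{n-1}}{\rho}\,\Delta_n'(\tau,A+\sigma_n\rho_{n-1}X)
=\frac{\rho_{n-1}}{\rho}\,\lambda_nC_nA^{\lambda_n-1}\big(1+o(1)\big)\to\frac1b,
\end{align*}
uniformly for bounded $X$.

Composing these limits, we see that $\Delta(\rho X)/\rho\to W(X)/b$ in the $C^1$ norm on compact subsets of the domain of $W$. For small $\rho$, the $R$ simple roots thus give $R$ distinct hyperbolic fixed points of $\Delta$. The corresponding limit cycles tend to $\gamma$, because $\tau\to0$ and their coordinates on all the transversals tend to zero.
\end{proof}

\subsection{Words close to the identity}

In this subsection $h_\eps\to h$ means the following: every segment in $(0,\infty)$ lies in the domain of $h_\eps$ for small $\eps>0$, and on it $h_\eps$ converges to $h$ uniformly with all derivatives.

\begin{definition}
The \textit{cost} $L(f)$ of a function $f\in C^\infty(0,\infty)$ is the least $L$ for which there are words $w_\eps$ of length at most $L$, given for all small $\eps>0$, such that
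\begin{align*}
w_\eps=\id+\eps f_\eps,\qquad f_\eps\to f.
\end{align*}
No regularity in $\eps$ is required. If there is no such $L$, we put $L(f)=\infty$.
\end{definition}

We write $[f,g]=fg'-f'g$.

\begin{proposition}\label{prop:cost}
The cost has the following properties:
\begin{enumerate}
\item $L(cf)\le L(f)$ for $c\in\R$, and $L(f+g)\le L(f)+L(g)$;
\item $L([f,g])\le2L(f)+2L(g)$;
\item $L\big(f(x^2)/x\big)\le L(f)+2$;
\item if $h_s\to h$ as $s\to\infty$ and $L(h_s)\le L$ for all $s\in\mathbb N$, then $L(h)\le L$;
\item $L(1)=L(x)=0$, $L(x^2)\le8$ and $L(x^3)\le8$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let the words $w_\eps=\id+\eps f_\eps$ and $\tilde w_\eps=\id+\eps g_\eps$ represent $f$ and $g$. By the inverse function theorem, $w_\eps^{-1}\to\id$ and $\tilde w_\eps^{-1}\to\id$.

1. The identity represents $0$, and $w_{c\eps}$ represents $cf$ for $c>0$. The words $w_\eps^{-1}=\id-\eps f_\eps\circ w_\eps^{-1}$ represent $-f$, and the words $w_\eps\circ\tilde w_\eps$ represent $f+g$.

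2. Put $\eta=\sqrt\eps$, $F=w_\eta$ and $G=\tilde w_\eta$. Then $G\circ F-F\circ G=\eps h_\eps$, where
\begin{align*}
h_\eps=f_\eta\int_0^1g_\eta'(x+s\eta f_\eta)\,ds-g_\eta\int_0^1f_\eta'(x+s\eta g_\eta)\,ds\to[f,g].
\end{align*}
Hence the words $G\circ F\circ(F\circ G)^{-1}=\id+\eps\,h_\eps\circ(F\circ G)^{-1}$ represent $[f,g]$.

3. Take the words $\sqrt{w_{2\eps}(x^2)}=\sqrt{x^2+2\eps f_{2\eps}(x^2)}$.

4. Let $w_{s,\eps}$ represent $h_s$. Choose a sequence $\eps_s$, strictly decreasing to zero, such that for $\eps\le\eps_s$ the function $(w_{s,\eps}-\id)/\eps$ is defined on $[1/s,s]$ and is within $1/s$ of $h_s$ in the $C^s$ norm there. Use the word $w_{s,\eps}$ for $\eps_{s+1}<\eps\le\eps_s$.

5. The functions $1$ and $x$ are represented by affine maps. For $a>0$ the words $\sqrt{(x+a)^2+2\eps}-a$ show that $L\big(1/(x+a)\big)\le2$. For $j=2,3$ the function
\begin{align*}
x^j\prod_{i=1}^4\Big(1+\frac{x}{is}\Big)^{-1}
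\end{align*}
is a linear combination of four such fractions, and it tends to $x^j$ as $s\to\infty$. It remains to apply properties 1 and 4.
\end{proof}

\subsection{Products and monomials}

It is convenient to put $\|f\|=L(f)+4$. This is not a norm, but $\|cf\|\le\|f\|$ and $\|f+g\|\le\|f\|+\|g\|$. In particular, real coefficients cost nothing, however large they are.

\begin{proposition}\label{prop:product}
For any functions $f_1,\ldots,f_r$, and for integers $h\ge1$ and $0\le a<2^h$,
\begin{align}
\|f_1\cdots f_r\|&\le(2r)^5\big(\|f_1\|+\cdots+\|f_r\|\big),\label{eq:product}\\
\|x^a\|&\le640\,h^7.\label{eq:monomial}
\end{align}
\end{proposition}

\begin{proof}
The identities on the left below are checked by expanding the brackets. The estimates on the right follow from them, one after another, by Proposition \ref{prop:cost}:
\begin{align*}
f'&=[1,f], & L(f')&\le2L(f),\\
xf'&=[x,f]+f, & L(xf')&\le3L(f),\\
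2x^2f'&=[x^2,xf']-[x^3,f'], & L(x^2f')&\le10L(f)+32,\\
2xf&=x^2f'-[x^2,f], & L(xf)&\le12L(f)+48,\\
2fg&=[f,xg]-[xf,g], & L(fg)&\le26\big(L(f)+L(g)\big)+192.
\end{align*}
Thus $\|fg\|\le26(\|f\|+\|g\|)$. Multiply $r$ functions along a binary tree of depth $\lceil\log_2r\rceil$. Since $26^{\lceil\log_2r\rceil}\le(2r)^5$, we get (\ref{eq:product}).

Starting from $x^2$ and applying property 3 of Proposition \ref{prop:cost} $i$ times, we obtain $L(x^{2^i+1})\le8+2i$. Differentiation gives $\|x^{2^i}\|\le20+4i\le20h$ for $i<h$. A nonconstant monomial $x^a$ is a product of at most $h$ such powers, so (\ref{eq:monomial}) follows from (\ref{eq:product}).
\end{proof}

\subsection{Reduction of Theorems \ref{th:main} and \ref{th:words} to the main lemma}

The following lemma will be proved in Section \ref{sec:poly}.

\begin{lemma}\label{lmm:main}
For every integer $d\ge2$ there is a real polynomial $P_d$ that changes sign at least $d^{2d^3}$ times on $(0,\infty)$, and
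\begin{align*}
\ln\|P_d\|\le\big(10+o(1)\big)\,d^2\ln d\qquad\text{as }d\to\infty.
\end{align*}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:words}]
Take $d=\big\lfloor0.44\sqrt{\ln n/\ln\ln n}\big\rfloor$ and $R=d^{2d^3}$. Then $d^2\ln d=(0.0968+o(1))\ln n$. For large $n$ we therefore have
\begin{align*}
L(P_d)\le n^{0.968+o(1)}\le\frac{n-1}2,\qquad
\ln R\ge0.085\,\ln n\sqrt{\frac{\ln n}{\ln\ln n}}\ge\ln\Phi(n).
\end{align*}
Let the words $w_\eps$, of length at most $L(P_d)$, represent $P_d$. Choose $R+1$ positive points at which $P_d$ takes nonzero values of alternating signs. For small $\eps$ the function $w_\eps-\id$ is defined on a segment containing these points and has the same signs at them. By Sard's theorem it has a regular value $c$ so small that $w_\eps-\id-c$ still has these signs. The word $w_\eps-c$ then has at least $R$ hyperbolic fixed points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
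Reversing the orientation of the surface replaces $\sigma$ by $-\sigma$. So we may assume that at least half of the signs $\sigma_1,\ldots,\sigma_{n-1}$ equal $1$. By Theorem \ref{th:words} and Lemma \ref{lmm:chain}, there is a chain of type $(\sigma_1,\ldots,\sigma_{n-1})$ for which (\ref{eq:model}) has at least $\Phi(n)$ simple roots. Its exponents form a point $\lambda^0\in\{1/2,1,2\}^{n-1}$ and have product $1$.

Keep the numbers $a_i$ and $b$ fixed. The simple roots persist when the exponents vary in a small neighbourhood $U'\subset(1/3,3)^{n-1}$ of $\lambda^0$. Put
\begin{align*}
U=\big\{\lambda\in U'\times(2,3):\ 1/2<\lambda_1\cdots\lambda_{n-1}<1\big\}.
\end{align*}
This set is open and nonempty, and its points satisfy (\ref{eq:products}). Proposition \ref{prop:birth} completes the proof.
\end{proof}

\section{A polynomial of small cost with many roots}\label{sec:poly}

In this section we prove Lemma \ref{lmm:main}. Fix $d\ge2$ and put
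\begin{align*}
m=d^2,\qquad D=2m^d,\qquad K=D^5.
\end{align*}
Our polynomial will change sign at least $D^{d^2}-1$ times, and its cost will be at most $D^{(5+o(1))d}$. All congruences below are taken modulo $d$.

\subsection{A forest and a quadratic form}

Let $\mathcal T$ be the set of nonempty sequences $\nu=(i_1,\ldots,i_r)$ of integers from $\{1,\ldots,m\}$ in which $i_{s+1}\le i_s-d$ for all $s<r$. We call $r$ the \textit{depth} of $\nu$ and $i(\nu)=i_r$ its \textit{index}. The set $\mathcal T$ is a forest. Its roots are $(1),\ldots,(m)$, and the children of $\nu$ are the sequences $\nu a=(i_1,\ldots,i_r,a)$ with $1\le a\le i(\nu)-d$.

Since $m=d^2$, the depth never exceeds $d$. A vertex is determined by the set of its entries, so the number $N$ of vertices satisfies
\begin{align*}
N\le m^d=D/2.
\end{align*}

For $1\le i,a\le m$ define
\begin{gather*}
\beta_i=K^{(m+1)(m-i)},\qquad \kappa_i=\beta_iK^{-i},\\
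p_{ia}=K^{-a}\sum_{\substack{a<s\le m\\ s\equiv i}}\beta_s,\qquad
c_{ia}=K^{-a}\sum_{\substack{a<s<i\\ s\equiv i}}\beta_s.
\end{gather*}
Two properties of these coefficients are essential. The number $p_{ia}$ depends on $i$ only through its residue modulo $d$, and $c_{ia}=0$ for $a\ge i-d$. Moreover, the $\kappa_i$ decrease, and
\begin{align}
0\le c_{ia}\le p_{ia}\le\sum_{a<s\le m}\beta_s\le2\beta_aK^{-m-1}\le\frac{2\kappa_a}{K}.\label{eq:small}
\end{align}

A \textit{labelling} is a map $\omega:\mathcal T\to\{0,\ldots,D-1\}$, $\nu\mapsto\omega_\nu$. On the space $\R^{\mathcal T}$ consider the bilinear form
\begin{align*}
B(\omega,\eta)=\sum_{\nu\in\mathcal T}\omega_\nu\Big(\sum_{a=1}^mp_{i(\nu)a}\,\eta_{(a)}-\sum_{1\le a\le i(\nu)-d}c_{i(\nu)a}\,\eta_{\nu a}\Big),
\end{align*}
and put
\begin{align}
Q(\omega)=\frac12\sum_\nu\kappa_{i(\nu)}\omega_\nu^2+B(\omega,\omega),\qquad
\ell(\omega)=\sum_\nu\beta_{i(\nu)}\omega_\nu.\label{eq:Q}
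\end{align}
On labellings, $\ell$ takes nonnegative integer values. We define
\begin{align}
P_d(x)=\sum_\omega(-1)^{\omega_{(m)}}e^{-TQ(\omega)}x^{\ell(\omega)},\label{eq:P}
\end{align}
where the sum is over all labellings and $T$ is a large number chosen below.

\begin{remark}
The form is designed so that, when $Q-t\ell$ is minimized, every vertex of index $i$ reads the $i$-th digit of $t$ in base $K$. To do so it needs the preceding digits, and it receives them from the roots through the coefficients $p_{ia}$. All vertices with congruent indices receive the same signal, so this signal also contains larger terms intended for the indices $i-d,i-2d,\ldots$ The vertex cancels them with the help of its children. Those terms involve only digits with numbers below $i-d$, which is why depth $d$ is enough for $d^2$ digits.
\end{remark}

\subsection{Sign changes}

For $j=(j_1,\ldots,j_m)\in\{0,\ldots,D-1\}^m$ define a number $t_j$ and a labelling $\omega^j$ by
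\begin{align*}
t_j=\sum_{a=1}^mj_aK^{-a},\qquad \omega^j_\nu=j_{i(\nu)}.
\end{align*}

\begin{lemma}\label{lmm:min}
Among all labellings, $\omega^j$ is the only point of minimum of the function $H=Q-t_j\ell$.
\end{lemma}

\begin{proof}
Let $\omega=\omega^j+\xi$ be another labelling. The $\xi_\nu$ are integers with $|\xi_\nu|<D$. Let $a_0$ be the least index of a vertex at which $\xi_\nu\ne0$, and put $\kappa=\kappa_{a_0}$. Since $B(\omega,\omega)-B(\omega^j,\omega^j)=B(\xi,\omega^j)+B(\omega,\xi)$, we have
\begin{align}
H(\omega)-H(\omega^j)=\frac12\sum_\nu\kappa_{i(\nu)}\xi_\nu^2+\sum_\nu q_{i(\nu)}\xi_\nu+B(\omega,\xi),\label{eq:diff}
\end{align}
where
\begin{align*}
q_i=\kappa_ij_i-\beta_it_j+\sum_{a=1}^m(p_{ia}-c_{ia})j_a.
\end{align*}
Here we used that $\omega^j_{(a)}=\omega^j_{\nu a}=j_a$, and that $c_{i(\nu)a}=0$ whenever the child $\nu a$ does not exist.

The first term of (\ref{eq:diff}) is at least $\kappa/2$.

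To estimate the second term, put $t^{(s)}=\sum_{a<s}j_aK^{-a}$, so that $0\le t^{(s)}\le1$. The number $K^a(p_{ia}-c_{ia})$ is the sum of $\beta_s$ over those $s\le m$ for which $s\equiv i$, $s\ge i$ and $s>a$. Changing the order of summation, we obtain
\begin{align*}
\sum_{a=1}^m(p_{ia}-c_{ia})j_a=\sum_{\substack{i\le s\le m\\ s\equiv i}}\beta_st^{(s)}.
\end{align*}
As $\kappa_ij_i+\beta_it^{(i)}=\beta_it^{(i+1)}$, this gives
\begin{align*}
q_i=\sum_{\substack{i<s\le m\\ s\equiv i}}\beta_st^{(s)}-\beta_i\big(t_j-t^{(i+1)}\big).
\end{align*}
By (\ref{eq:small}), the sum lies between $0$ and $2\kappa_i/K$. Also $0\le t_j-t^{(i+1)}\le2DK^{-i-1}$. Hence $|q_i|\le2D\kappa_i/K$. Only vertices of index at least $a_0$ contribute to the second term of (\ref{eq:diff}), so its absolute value is at most $2ND^2\kappa/K$.

The third term consists of at most $2Nm$ summands of the form $\omega_\nu p_{i(\nu)a}\xi_{(a)}$ or $-\omega_\nu c_{i(\nu)a}\xi_{\nu a}$. Such a summand vanishes if $a<a_0$. If $a\ge a_0$, then by (\ref{eq:small}) its absolute value is at most $2D^2\kappa/K$.

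Altogether,
\begin{align*}
H(\omega)-H(\omega^j)\ge\kappa\Big(\frac12-\frac{6NmD^2}{K}\Big)>0,
\end{align*}
because $N\le D/2$, $m\le D/2$, $K=D^5$ and $D\ge32$.
\end{proof}

At the point $x_j=e^{Tt_j}$, the term of (\ref{eq:P}) that corresponds to $\omega$ has absolute value $e^{-T(Q(\omega)-t_j\ell(\omega))}$. There are finitely many $j$ and $\omega$. By Lemma \ref{lmm:min} we can therefore fix $T$ so large that, for every $j$, the term with $\omega=\omega^j$ outweighs all the others together. Then $P_d(x_j)$ is nonzero and has the sign $(-1)^{j_m}$.

Since $D\le K$, the order of the points $x_j$ is the lexicographic order of the vectors $j$. When $j$ is replaced by its successor, $j_m$ either increases by $1$ or drops from $D-1$ to $0$. The number $D$ is even, so the parity of $j_m$ changes in both cases. Thus $P_d$ changes sign at least $D^m-1\ge d^{2d^3}$ times.

\subsection{The estimate of the cost}

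We first remove the interaction between the roots and the other vertices. For $e=1,\ldots,d$ put
\begin{align*}
y_e(\omega)=\sum_{\nu:\ i(\nu)\equiv e}\omega_\nu.
\end{align*}
For every labelling, the vector $y(\omega)=(y_1(\omega),\ldots,y_d(\omega))$ belongs to the set $Y=\{0,\ldots,D^2-1\}^d$. Since $p_{ia}$ depends on $i$ only modulo $d$, the part of $Q$ that contains these coefficients equals
\begin{align}
\sum_{e=1}^dy_e(\omega)\sum_{a=1}^mp_{ea}\,\omega_{(a)}.\label{eq:global}
\end{align}

Let $Z=\{1,\ldots,D^2\}^d$, and write $z^y=z_1^{y_1}\cdots z_d^{y_d}$. The matrix $(z^y)_{z\in Z,\,y\in Y}$ is a Kronecker power of a Vandermonde matrix, so it is invertible. Hence there are real numbers $\mu(y,z)$ such that for all $y,y'\in Y$
\begin{align*}
\sum_{z\in Z}\mu(y,z)\,z^{y'}=\begin{cases}1,&y'=y,\\0,&y'\ne y.\end{cases}
\end{align*}
Split the sum (\ref{eq:P}) according to the value $y$ of $y(\omega)$, and in each part replace $y(\omega)$ by $y$ in (\ref{eq:global}). Then express the condition $y(\omega)=y$ by the last formula. The result is
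\begin{align}
P_d=\sum_{y\in Y}\sum_{z\in Z}\mu(y,z)\,P_{y,z},\label{eq:split}
\end{align}
where
\begin{align*}
P_{y,z}(x)=\sum_\omega\prod_{\nu\in\mathcal T}\Big(\varphi_\nu(\omega_\nu)\,x^{\beta_{i(\nu)}\omega_\nu}\prod_{1\le a\le i(\nu)-d}\exp\big(Tc_{i(\nu)a}\,\omega_\nu\omega_{\nu a}\big)\Big).
\end{align*}
This sum is again over all labellings, and the $\varphi_\nu(l)$ are real constants depending on $y$ and $z$. Explicitly, if $\nu$ is not a root and $i(\nu)\equiv e$, then $\varphi_\nu(l)=z_e^l\exp(-T\kappa_{i(\nu)}l^2/2)$. For a root $(a)$ this expression is multiplied by $\exp(-Tl\sum_{s=1}^dy_sp_{sa})$, and for the root $(m)$ also by $(-1)^l$.

In $P_{y,z}$ only parents and their children interact, so the summation can be carried out from the leaves to the roots. For a vertex $\nu$ and a real number $u>0$ define recursively the polynomial
\begin{align}
G_{\nu,u}(x)=\sum_{l=0}^{D-1}u^l\varphi_\nu(l)\,x^{\beta_{i(\nu)}l}\prod_{1\le a\le i(\nu)-d}G_{\nu a,\;\exp(Tc_{i(\nu)a}l)}(x).\label{eq:G}
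\end{align}
Expanding the products shows that
\begin{align}
P_{y,z}=G_{(1),1}\,G_{(2),1}\cdots G_{(m),1}.\label{eq:roots}
\end{align}

Every exponent $\beta_il$ in (\ref{eq:G}) is less than $K^{m^2}$. By (\ref{eq:monomial}),
\begin{align*}
\|x^{\beta_il}\|\le M,\qquad\text{where}\quad M=640\,\lceil5m^2\log_2D\rceil^7=d^{O(1)}.
\end{align*}
Put $J=D(2m)^6$. We claim that for every vertex $\nu$ of depth $r$ and every $u$,
\begin{align*}
\|G_{\nu,u}\|\le J^{d-r+1}M.
\end{align*}
We use downward induction on $r$; vertices of depth $d$ have no children. The sum (\ref{eq:G}) is a linear combination of $D$ products. Each product has at most $m$ factors, namely one monomial and at most $m-d$ polynomials attached to the children. Each factor $f$ satisfies $\|f\|\le J^{d-r}M$. By (\ref{eq:product}),
\begin{align*}
\|G_{\nu,u}\|\le D\,(2m)^5\,m\,J^{d-r}M\le J^{d-r+1}M,
\end{align*}
as claimed.

Applying (\ref{eq:product}) to (\ref{eq:roots}), we get $\|P_{y,z}\|\le(2m)^6J^dM$. The sum (\ref{eq:split}) has $D^{4d}$ terms, so
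\begin{align*}
\|P_d\|\le D^{5d}(2m)^{6d+6}M.
\end{align*}
Since $\ln D=2d\ln d+\ln2$, we conclude that $\ln\|P_d\|\le10d^2\ln d+O(d\ln d)$. This proves Lemma \ref{lmm:main}, and with it Theorems \ref{th:main} and \ref{th:words}. \qed

\section{Fixed points on the real line}

For chains of type $(1,\ldots,1)$, the model equation takes the form
\begin{align}
a_n+\Big(a_{n-1}+\cdots\big(a_2+(a_1+x^{\lambda_1})^{\lambda_2}\big)^{\lambda_3}\cdots\Big)^{\lambda_n}=bx.\label{eq:line}
\end{align}
It is considered on the interval where the bases of all the powers are positive. Panazzolo \cite{P} studied the maximal number $\mathrm{fp}(n)$ of its isolated solutions, over all real $a_i$, $\lambda_i$ and all $b>0$. He proved that $\mathrm{fp}(2)=3$ and $\mathrm{fp}(3)=5$, and he noted that fewnomial theory gives $\mathrm{fp}(n)\le2^{O(n^2)}$. Our construction rules out a polynomial bound, even for equations that contain only squares and square roots.

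\begin{theorem}\label{th:line}
For every sufficiently large $n$ there are $\lambda_1,\ldots,\lambda_n\in\{1/2,1,2\}$, real numbers $a_1,\ldots,a_n$ and $b>0$ such that (\ref{eq:line}) has at least $\Phi(n)$ simple solutions. In particular, $\mathrm{fp}(n)\ge\Phi(n)$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lmm:chain}, with $r=n$ and all $\sigma_i=1$, to the word of Theorem \ref{th:words}.
\end{proof}

\section{Open questions}

Together with Kaloshin's estimate, our result gives, for large $k$,
\begin{align*}
\frac{(\ln k)^{3/2}}{12\sqrt{\ln\ln k}}\le\ln E(k)\le25k^2.
\end{align*}
Polynomial growth is excluded, but the gap is still wide.

\begin{question}
Is there $c>0$ such that $E(k)\ge\exp(k^c)$ for all large $k$?
\end{question}

By the argument of Section \ref{sec:reduction}, a positive answer would follow from polynomials of cost at most $L$ with $\exp(L^{c'})$ sign changes on $(0,\infty)$, for some $c'>0$ and all large $L$.

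The set $U$ in Theorem \ref{th:main} comes from a perturbation argument near a highly resonant tuple of exponents, and we have no estimate of its size.

\begin{question}
How large, in the sense of Lebesgue measure, is the set of those $\lambda\in(1/3,3)^n$ for which the cyclicity is at least $\Phi(n)$?
\end{question}

\end{document}
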